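# A formula for the $L^2$-Betti numbers of the bridgeless graph complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every genus, the $L^2$-Betti numbers of the commutative complex of bridgeless graphs. They vanish in odd genus. In genus $2h$ exactly one is nonzero, and up to an explicit factor it is the Masur–Veech volume of the stratum $\mathcal H(2h-2)$. The homology with coefficients in high symmetric powers concentrates in the same degree. The proof turns a graph carrying a complex flow into a translation surface, and ends with an enumeration of graphs.

## 1. Introduction

Let $F_g$, $g\ge2$, be the free group of rank $g$, and put $U=H_1(F_g,\mathbb C)$. The reduced Outer space of [CuV] is a union of open simplices, which $\mathrm{Out}(F_g)$ permutes with finite stabilizers and finitely many orbits. They are indexed by the graphs $\sigma$, which we call *cells*, with the following properties:

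- $\sigma$ is connected and its vertices have valence at least $3$;
- no edge of $\sigma$ is a bridge;
- an isomorphism $\pi_1(\sigma)\cong F_g$ is given up to conjugation.

A cell with $3g-3-k$ edges has *codimension* $k$, and it is oriented by ordering its edges. Let $P_k$ be the vector space of oriented cells of codimension $k$. Let $\partial:P_k\to P_{k-1}$ be the sum of the vertex splittings which create no bridge. For a representation $V$ of $\mathrm{Out}(F_g)$ we put
$$H^k(V)=H^k\big(\mathrm{Hom}_{\mathrm{Out}(F_g)}(P_\bullet,V)\big),\qquad 0\le k\le 2g-3 .$$
This is the homology, in $3g-3-k$ edges and with coefficients in $V$, of the bridgeless part of Kontsevich's commutative graph complex [Ko], [CoV]. The other orientation convention amounts to tensoring $V$ with $\det U$.

An enumeration of graphs gives the Euler characteristic of this complex, but it does not tell in which degrees the homology lies. We answer this question for two kinds of coefficients. The first is the regular representation, whose von Neumann dimensions are the $L^2$-Betti numbers $b^{(2)}_k$. The second is the space $V_N$ of homogeneous polynomials of large degree $N$ on $U$, which is the coefficient system of Jacobi diagrams with $N$ legs.

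Define rational numbers $a_h$ recursively by
$$\mathcal F(y)=1+\sum_{h\ge1}(2h-1)a_hy^{2h},\qquad \frac{1}{(2h)!}[y^{2h}]\,\mathcal F(y)^{2h}=[y^{2h}]\,\frac{y/2}{\sin(y/2)}. \tag{1.1}$$
By [Sa] and [CMSZ], the Masur–Veech volume of $\mathcal H(2h-2)$ is $2(2\pi)^{2h}a_h/(2h-1)!$. Our results are the following.

**Theorem 1.1.** *We have $b^{(2)}_k=0$ for $k\ne g/2$. If $g=2h$, then $b^{(2)}_h=a_h$.*

**Theorem 1.2.** *As $N\to\infty$, uniformly over the finite dimensional unitary representations $W$,*
$$\dim H^k(V_N\otimes W)=o(N^{g-1})\dim W\qquad\text{for }k\neq g/2 .$$
*If $g=2h$, then*
$$\dim H^h(V_N\otimes W)+\dim H^h(V_{N+1}\otimes W)\sim 2a_h\frac{N^{g-1}}{(g-1)!}\dim W .$$

**Corollary 1.3.** *The $L^2$-homology of the full commutative graph complex, in which bridges are allowed, vanishes on graphs with fewer than $5g/2-3$ edges.*

For the full complex with coefficients in $V_N$, genus $2$ is worked out in [CCTW]. The top degree is studied in genus $3$ in [MO] and in genus $4$ in [Ku]. We know of no earlier result which locates the homology in all genera. The sphericity of the boundary of Outer space, discussed as an open question in [Brü], would give vanishing below $2g-1$ edges. Closely related bridgeless complexes compute the weight zero cohomology of the moduli space of curves of compact type [Bra]. We make no claim about trivial coefficients, nor about the remaining degrees of the full complex.

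Several of our tools are borrowed. Delaunay triangulations of translation surfaces come from [MS]. The reduction of Section 2.2 is a discrete Morse flow in the sense of [Fo]; flip complexes of planar point sets appear in [LMW]. The Levi form of the area is used on strata in [Mo]. High symmetric powers are treated as sections of a line bundle in [BMZ]. Our spectral estimate is Demailly's [D1], and the idea of differentiating a Gram determinant with respect to the weight is that of [BB].

## 2. Flows on graphs and translation surfaces

In Sections 2–4, $G$ is a torsion-free subgroup of finite index in $\mathrm{Out}(F_g)$ which acts trivially on $\det U$. It acts freely on cells. We put $n=g-1$ and $\mathbb P=\mathbb P(U)$.

### 2.1. Polygons

An oriented edge $e$ of a cell is an element of $H^1(F_g,\mathbb Z)$, so it takes a value $v_e$ on each $v\in U$. The outgoing values at a vertex add up to zero. Laid head to tail in a cyclic order, they form a closed polygon. The *polygon of the vertex* is one of largest signed area.

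Exchanging two consecutive blocks of sides, with sums $z$ and $z'$, changes the signed area by $-z\wedge z'$. Hence the polygon of a vertex lies to the left of each of its sides.

A *cotree* is a set $B$ of edges which is a basis of $H^1(F_g,\mathbb Q)$. Put $E_B=\sum_{e\in B}|v_e|^2$ and
$$A_\sigma=\text{total area of the polygons},\qquad E_\sigma=\min_BE_B,\qquad \ell_\sigma=\min_e|v_e|^2 .$$
These functions of $v$ are locally Lipschitz, and they are multiplied by $|t|^2$ under $v\mapsto tv$. Each $E_B$ is comparable to $\max_e|v_e|^2$. We write $\tau\preceq\sigma$ if $A_\tau\le A_\sigma$, $E_\tau\le E_\sigma$ and $\ell_\tau\le\ell_\sigma$.

Call $v$ *generic* if it takes non-parallel values on independent integral classes and no polygon has four cocircular vertices. Generic vectors are dense.

Every outgoing half-edge lies on a simple oriented cycle, which leaves its vertex only once. So the outgoing classes at a vertex are nonzero, and no two are positively proportional. For generic $v$ the polygons are therefore strictly convex, and their cyclic orders are unique.

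**Lemma 2.1.** *If $\tau$ occurs in $\partial\sigma$, then $\tau\preceq\sigma$. For generic $v$, we have $A_\tau=A_\sigma$ exactly when the splitting cuts a polygon along a diagonal.*

**Proof.** The edges and cotrees of $\sigma$ are edges and cotrees of $\tau$. The two new polygons glue, along the new edge, to a closed polygon on the sides of the old one, and signed areas add. □

### 2.2. The Delaunay reduction

Let $\tau$ be trivalent, with nondegenerate triangles. An edge is *illegal* if its two opposite angles add up to more than $\pi$. The cell is *Delaunay* if it has no illegal edge.

Suppose that the angles opposite to $e$ add up to at least $\pi$. Then $|v_e|^2\ge|v_a|^2+|v_b|^2$ in one of the two triangles. In any cotree, $e$ can be exchanged for $a$ or for $b$. Consequently
$$|v_e|^2\ge2\ell_\tau,\qquad E_B\ge E_\tau+\ell_\tau\quad\text{whenever }e\in B. \tag{2.1}$$

**Lemma 2.2.** *Any set of illegal edges is a forest, and the triangles of each of its components glue to a strictly convex polygon.*

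**Proof.** Start from a triangle $T$ and develop in the plane all non-backtracking paths across the given edges. If $T'$ is reached from $T$ across $e$, its third vertex lies in the cap cut by $e$ from the circumdisc of $T$. The caps of $T'$ over its other two sides lie in the same cap.

By induction, the developed triangles have disjoint interiors and lie in the circumdisc of $T$. Their areas are bounded below, so they are finitely many and there is no cycle. Their union lies in the circumdisc of each of them, so all its vertices are extreme points. □

**Proposition 2.3.** *For generic $v$ there are maps $\Phi_v:P_k\to P_k$ and $b_v:P_k\to P_{k+1}$, depending equivariantly on $v$, such that $1-\Phi_v=\partial b_v+b_v\partial$ and:*

*i) the cells occurring in $\Phi_v\sigma$ and $b_v\sigma$ are $\preceq\sigma$; their coefficients, and the number of splittings and contractions leading to them, are bounded in terms of $g$;*

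*ii) $\Phi_v$ fixes the Delaunay cells, and every non-Delaunay cell $\tau$ in $\Phi_v\sigma$ satisfies $E_\tau+\ell_\tau\le E_\sigma$.*

**Proof.** Lift the vertices of a polygon to the paraboloid $|x|^2$. The upper convex hull gives the only triangulation of the polygon whose diagonals are all illegal. By Lemma 2.2, the cells are thus partitioned into cubes
$$\{\tau/S:\ S\text{ a set of illegal edges of }\tau\},\qquad\tau\text{ trivalent}.$$
The area is constant on each cube. So are $E$ and $\ell$, by (2.1).

Let $\nu_\sigma$ be the total volume between the upper hulls and the paraboloid. It is constant on cubes, and it drops when we cut along a diagonal which is not in the upper hull. Hence $\partial=\partial_0+\partial_1$, where $\partial_0$ preserves cubes and $\partial_1$ lowers $(A,\nu)$ lexicographically.

On a cube with at least one illegal edge, let $\iota$ be the average of the signed contractions of these edges, so that $\partial_0\iota+\iota\partial_0=1$. On Delaunay cells put $\iota=0$. The chain map $\phi=1-\partial\iota-\iota\partial$ fixes Delaunay cells and lowers $(A,\nu)$ on all others.

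Let $m$ exceed the number of cells which collapse to a given marked rose. Put
$$\Phi_v=\phi^m,\qquad b_v=\iota(1+\phi+\dots+\phi^{m-1}).$$
Then i) holds.

For ii), let $B$ be a minimal cotree of $\sigma$. A non-Delaunay term of $\phi^m\sigma$ is reached through $m+1$ distinct cells, and not all of them can contain $B$. At some stage an edge of $B$ is therefore illegal and is contracted. There $E+\ell\le E_B=E_\sigma$ by (2.1), and afterwards $E+\ell$ does not increase. □

### 2.3. Surfaces

Consider translation surfaces $(S,\omega,\Sigma)$, where $\Sigma$ is a nonempty finite set containing the zeros of $\omega$, marked by $\pi_1(S\setminus\Sigma)\cong F_g$. Let $\mathcal X$ be the space of these surfaces modulo $\mathbb C^*$. We use the following standard facts (see [MS], [BS]).

- The group $G$ acts freely and properly on $\mathcal X$. The class $[\omega]\in H^1(S,\Sigma;\mathbb C)\cong U$ defines a local biholomorphism $\mathcal X\to\mathbb P$.
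- If $S$ has genus $h$, its area is a Hermitian form on $U$ of signature $(h,h)$ and nullity $g-2h$.
- Each surface has a canonical Delaunay decomposition into inscribed polygons. Its subdivisions into triangles are exactly the triangulations without illegal edges. Their open circumdiscs are immersed in $S\setminus\Sigma$.

The dual graph of a triangulation carries a nowhere zero flow, so it is a cell. Conversely, a trivalent cell with nondegenerate triangles gives a surface $X_\tau(v)$. By (2.1), the values $A,E,\ell$ of a Delaunay triangulation depend only on the surface. The sets $\{\ell\ge cA\}$, $c>0$, are compact modulo $G$.

We orient a triangulation by the cyclic orders at its vertices, as in [CoV]. The boundary of a cell with one quadrilateral is then the IHX relation. It consists of the difference of the two triangulations and of at most one further term.

**Lemma 2.4.** *Each $X_0\in\mathcal X$ has a neighbourhood on which, for some $\eta>0$, the following holds. Delaunay triangulations subdivide the Delaunay decomposition of $X_0$, and all subdivisions of the latter have the same $A,E,\ell$. Any two subdivisions into triangles satisfy $\tau-\tau'=\partial z+y$, where $z$ consists of subdivisions, and $y$ consists of cells $\preceq\tau$ of area at most $(1-\eta)A$.*

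**Proof.** The first assertions follow from continuity and (2.1). Triangulations of a convex polygon are connected by flips. The third term of each flip has smaller area at $X_0$, hence uniformly smaller area nearby. □

The next lemma is essentially contained in [MS].

**Lemma 2.5.** *In a Delaunay triangulation $\tau$:*

*i) the product of the shortest side of a triangle and another of its sides is at most $16A$;*

*ii) if $|v_w|^2/A$ is large, the edge $w$ lies on a simple cycle $Z$ of $\tau$, formed by the triangles met by a closed geodesic of period $c$, with $|c|\le2A/|v_w|$. The edges of $Z$ satisfy $|\mathrm{Re}(v_e\bar c)|\le|c|^2$. The third sides of these triangles have length at most $|c|$, and $c$ is a signed sum of some of them.*

**Proof.** If the circumradius $R$ is at most $2\sqrt A$, then i) is clear. Otherwise the concentric disc of radius $\sqrt A$ is not embedded, and it contains a primitive closed geodesic of period $c$, with $|c|<R$. The immersion of the circumdisc extends periodically to the strip swept by the chords parallel to $c$ and longer than $|c|$. This gives a cylinder of height greater than $R$, whence $|c|\le A/R$.

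The vertices lie outside the strip, on two opposite arcs with chord $c$. Two of them share an arc, which proves i). A long side joins the two arcs, so it crosses the cylinder and satisfies $|\mathrm{Re}(v_e\bar c)|\le|c|^2$.

The next triangle across a long side gives the same cylinder, because a short closed geodesic through the midpoint of that side stays in the first cylinder. Continuing around the cylinder proves ii). □

## 3. The curvature of the area

From now until the end of Section 4, fix $k\ne g/2$. For a real $(1,1)$-form $\Theta$ in dimension $n$, let $\mu(\Theta)$ be $|\Theta^n|$ where $\Theta$ has $k$ negative and $n-k$ positive eigenvalues, and zero elsewhere.

If $\pm\Theta\le\Omega$, $\pm\Xi\le\Omega$ and $0\le t\le1$, then
$$\mu(\Theta+t\Xi)\le\mu(\Theta)+Ct\,\Omega^n , \tag{3.1}$$
since the signature cannot change unless the determinant vanishes.

The form $dd^c\log A$ at $[v]$ is a positive multiple of the restriction of $A$ to $v^\perp$. It is degenerate when $g>2h$, and it has $h$ negative eigenvalues when $g=2h$. Therefore
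$$\mu(dd^c\log A)=0. \tag{3.2}$$
This is the source of the degree $g/2$. The area can be much smaller than $E$, so we shall have to perturb it.

Let $\min_\theta$ be the regularized minimum of [D2, Lemma I.5.18]. It is smooth, symmetric, concave and nondecreasing. It commutes with adding a constant, differs from $\min$ by at most $\theta$, and ignores arguments exceeding the minimum by more than $2\theta$.

For a trivalent cell $\tau$, let $\mathcal D_\tau\subset\mathbb P$ be the set where it is Delaunay. For small $\delta,\epsilon,\theta>0$ and for $s\ge0$, put
$$\gamma=\min\nolimits_\theta\{\log(A+\delta E_B)\}_B,\qquad \gamma'=\min\nolimits_\theta\big(\gamma-s/\epsilon,\ \min\nolimits_\theta\{\log|v_e|^2\}_e\big),$$
$$\psi_s=(1-\epsilon)\gamma+\epsilon\gamma' .$$

**Proposition 3.1.** *There are constants $m(\delta)$ and $C_\delta$, independent of $\epsilon,\theta,s$, such that $m(\delta)\to0$ as $\delta\to0$ and*
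$$\int_{\mathcal D_\tau}\mu(dd^c\psi_s)\le m(\delta)+C_\delta\,\epsilon .$$

**Proof.** We may fix the cyclic orders at the vertices, so that $A$ is a Hermitian form.

*Reduction to $\gamma$.* Extend each $A+\delta E_B$, from a neighbourhood of $\{A\ge0\}$, to a smooth positive homogeneous function on $U\setminus0$. Let $\omega_0=dd^c\log|v|^2$. By concavity, $dd^c\gamma$ and $dd^c\gamma'$ are at most $K\omega_0$ off the hyperplanes $v_e=0$, with $K=K(\delta)$. There the form
$$\Omega=dd^c\Big(4K\log|v|^2-\gamma-\gamma'+\sum_e\log|v_e|^2\Big)$$
dominates $\pm dd^c\gamma$ and $\pm dd^c(\gamma'-\gamma)$.

Its potential is locally bounded above, so $\Omega$ extends to a closed positive current of fixed degree on $\mathbb P$. Hence $\int\Omega^n\le C_\delta$ off the hyperplanes. By (3.1), it remains to bound $\int\mu(dd^c\gamma)$.

*A local estimate.* Let $u$ be smooth on a bounded convex subset of $\mathbb C^n=\mathbb R^{2n}$, with $|\nabla u|\le C_0$ and $D^2u\le C_0$. Put $\varphi=(C_0+1)|x|^2-u$. Then $\pm dd^cu\le dd^c\varphi$ and $D^2\varphi\ge1$. Thus $(dd^c\varphi)^n\le C\det D^2\varphi\,dx$, and $\nabla\varphi$ is injective. For every measurable subset $T$ we get
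$$\int_T(dd^c\varphi)^n\le C\,\mathrm{vol}\,\nabla\varphi(T)\le C\sup_T\big(|x_1|+|\partial_1u|\big). \tag{3.3}$$
The hypotheses on $u$ are preserved by $\min_\theta$.

*Covering $\mathcal D_\tau$.* For $[v^0]\in\mathcal D_\tau$, use the norm $\|\xi\|=\max_e|\xi_e|/|v^0_e|$. The Hermitian forms $E_B/E_B(v^0)$ are uniformly bounded in this norm. So is $A/A(v^0)$, by Lemma 2.5 i).

Let $\Pi$ be the ball of a small fixed radius about $v^0$. As a chart of $\mathbb P$ we may use any hyperplane through $v^0$ given by a linear form of bounded norm, with coordinates in which $\|\cdot\|$ is uniformly equivalent to the Euclidean norm. The functions $\log(A+\delta E_B)$ then have uniformly bounded first and second derivatives on $\Pi$.

By (3.3), the integral $I$ of $\mu(dd^c\gamma)$ over $\Pi\cap\mathcal D_\tau$ is uniformly bounded. We improve this bound in three ways, evaluating $A,E,\ell$ at $v^0$.

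a) Suppose $t=\delta E/A\le1$. Then $\gamma=\log A+tu$, with $u$ as in the local estimate. By (3.1), (3.2) and (3.3), $I\le C\delta E/A$.

b) Suppose $A/E$ is small, and apply Lemma 2.5 ii) to the longest edge $w$. The same cycle $Z$ serves on all of $\Pi\cap\mathcal D_\tau$. The period $c$ is a linear form which vanishes on $Z\in U$, and $c/c(v^0)$ has bounded norm. Use the chart $c(v)=c(v^0)$, with first coordinate
$$z_1=v_w\bar c\,/\,(|v^0_w||c|)$$
and with the other coordinates vanishing on $Z$.

Varying $x_1=\mathrm{Re}\,z_1$ twists the cylinder, so $\partial_1A=0$. On $\Pi\cap\mathcal D_\tau$ the lemma gives
$$|x_1|+|\partial_1E_B|/E_B\le C|c|/|v_w| .$$
By (3.3), $I\le CA/E$.

c) Suppose $t=\delta^{-1}\sqrt{\ell/E}\le1$. Take a simple cycle $Z$ through the shortest edge $e$, and put $\xi=v^0_eZ$. Then $\|\xi\|=1$, and $v^0$ stays at a definite distance from $\mathbb C\xi$. Choose the chart so that $\partial/\partial z_1=\xi$.

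All entries of $\xi$ have modulus at most $\sqrt\ell$. Hence the first and second derivatives of $\log(A+\delta E_B)$ which involve $z_1$ are $O(t)$. Replace $z_1$ by $\sqrt t\,z_1$. Then (3.3) applies and gives $I\le C\sqrt t$.

Altogether
$$I\le C\min\{\delta^{1/2},\ \delta^{-1/2}(\ell/E)^{1/4}\}.$$
A net in the coordinates $\log v_e$ covers the part of $\mathcal D_\tau$ where $e^{-i-1}<\ell/E\le e^{-i}$ by at most $C(1+i)^{3g}$ balls. So we may take
$$m(\delta)=C\sum_{i\ge0}(1+i)^{3g}\min\{\delta^{1/2},\delta^{-1/2}e^{-i/4}\},$$
which tends to zero with $\delta$. □

## 4. The cohomology with polynomial coefficients

Put $\mathcal H=H^k(\mathrm{Hom}_G(P_\bullet,V_N\otimes W))$. It contains $H^k(V_N\otimes W)$, and its dimension is $O(N^n\dim W)$. Take any sequence of pairs $(N,W)$, with $N\to\infty$, along which
$$\dim\mathcal H/(N^n\dim W)\to\beta .$$
The first part of Theorem 1.2 says that $\beta=0$. No constant below depends on $N$ or $W$. The sign $\lesssim$ denotes inequality up to a power of $N$.

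### 4.1. Norms

The bundle $\mathcal O(N)$ has no higher cohomology. Hence $\mathcal H$ is the $k$-th cohomology of
$$\mathrm{Hom}_G\big(P_\bullet,\ \Omega^{0,\bullet}(\mathbb P,\mathcal O(N))\otimes W\big),$$
whose total differential we call $D$.

A *weight* is an equivariant family of positive continuous functions $f_\sigma$ on $U\setminus0$, homogeneous like $E$. It defines a norm
$$\|F\|_f^2=\sum_{\sigma\bmod G}\int_{\mathbb P}|F(\sigma)|^2f_\sigma^{-N},$$
computed with fixed orbit representatives and a fixed metric on $\mathbb P$.

The operator $\bar\partial$ on $\mathcal O(N)$ can be solved with uniform $L^2$ bounds in the Fubini–Study metric. Doing so repeatedly, we replace a cocycle $F$, linearly, by a cohomologous polynomial cocycle of supremum norm at most $e^{CN}\|F\|_f$. In particular, the quotient seminorm on $\mathcal H$ is a Hermitian norm. Let $\Lambda(f)$ be the logarithm of its Gram determinant in a fixed basis, divided by $N^{n+1}\dim W$.

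Fix small $\delta,\epsilon>0$ and a number $L\ge1$. For $0\le s\le L$ put
$$q=A+\delta E,\qquad p=\epsilon\log(q/\ell),$$
$$f_s=\max\big\{e^{-L-2}q,\ \min\{e^{-s}q,\ q^{1-\epsilon}\ell^{\epsilon}\}\big\}.$$
The weight $f_s$ is a nondecreasing Lipschitz function of $q$ and $\ell$. It does not depend on $s$ where $p\ge L$. Since $f_L\le e^{-L}q$,
$$\liminf\big(\Lambda(f_L)-\Lambda(q)\big)\ge L\beta. \tag{4.1}$$

**Lemma 4.1.** $\limsup\big(\Lambda(f_0)-\Lambda(q)\big)\le C_\delta+C\epsilon(L+2)$.

**Proof.** Lift $\mathcal H$ to polynomial cocycles as above, using the weight $q$. Require each $F(\sigma)$ to be divisible by $v_e^{\lceil\epsilon N\rceil}$ for every edge $e$ of $\sigma$. This imposes at most $C\epsilon N^n\dim W$ linear conditions.

On the resulting subspace, the Schwarz lemma gives $\|\cdot\|^2_{f_0}\le e^{C_\delta N}\|\cdot\|_q^2$. On all of $\mathcal H$ we have $\|\cdot\|^2_{f_0}\le e^{(L+2)N}\|\cdot\|^2_q$. The min-max principle concludes the proof. □

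### 4.2. From graphs to surfaces

Put $\rho=e^{-(L+3)/\epsilon}$ and $Y_0=\{\ell>\rho q/2\}\subset\mathcal X$. This set is relatively compact modulo $G$. The *generators* over $[v]$ are the cells and the points of $Y_0$ above $[v]$.

We consider linear maps $x\mapsto\sum_yM_{xy}\,y$ on generators. Their coefficients are smooth functions or $(0,\ast)$-forms in $[v]$, and they may depend on $N$. Such a map is *controlled* if:

- $y$ is a bounded number of splittings and contractions away from $x$, a surface being represented by its Delaunay cells;
- the coefficients and their derivatives of each order are $\lesssim1$;
- on the support of $M_{xy}$ we have $q_y\le q_x+Cq_x/N$ and $\ell_y\le\ell_x+Cq_x/N$.

For maps which are not equivariant, the constants may depend on the cell $x$. A controlled map is *negligible* if, for some $\eta>0$, every point of the support of $M_{xy}$ satisfies
$$q_y\le(1-\eta)q_x\qquad\text{or}\qquad\ell_y\le(\rho+C/N)\,q_x .$$
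Negligible maps form a two-sided ideal which is stable under $\bar\partial$. We write $\equiv$ for congruence modulo this ideal.

The transpose of an equivariant controlled map has norm $\lesssim1$ for every $f_s$. Now let $M$ be negligible. Where $p_x\le L+1$, either alternative gives
$$f_{s,y}\le e^{-2t_0}f_{s,x} \tag{4.2}$$
for large $N$, with $t_0>0$ independent of $s$. Elsewhere $f_{s,x}$ does not depend on $s$. Hence
$$\|M^*F\|_{f_{s+t}}\lesssim\|F\|_{f_s}\qquad\text{for }0\le t\le t_0. \tag{4.3}$$

**Proposition 4.2.** *There are equivariant controlled maps with function coefficients: $r$ from trivalent cells to surfaces, $j$ from surfaces to trivalent cells, and $\kappa:P_i\to P_{i+1}$. They satisfy*
$$r\partial\equiv0,\qquad\bar\partial r\equiv0,\qquad rj\equiv1,\qquad 1-jr\equiv\partial\kappa+\kappa\partial ,$$
*where $r$ is extended by zero to the other cells.*

**Proof.** For generic $v$, the maps $\Phi_v$ and $b_v$ are controlled within distance $O(1/N)$ of $[v]$. A non-Delaunay term $\tau$ of $\Phi_v\sigma$ satisfies $q_\tau+\delta\ell_\tau\le q_\sigma$ at $v$, so it is negligible. In particular $\Phi_v\equiv0$ in positive codimension.

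Define $r_v\sigma$ near $[v]$ as follows. Keep the Delaunay terms of $\Phi_v\sigma$ with $\ell_\tau(v)>\rho q_\tau(v)$, and replace each $\tau$ by $X_\tau$. The discarded terms are negligible. Since $\Phi_v$ commutes with $\partial$, we have $r_v\partial\equiv0$.

Let $v'$ be generic and within $O(1/N)$ of $v$. Let $\tau$ be the Delaunay cell of a surface over $[v']$ in a fixed compact subset of $\mathcal X$. By Lemma 2.4 and compactness, $\tau$ differs from the Delaunay cell of $X_\tau(v)$ by the boundary of a controlled chain and by negligible terms. Thus
$$r_v\tau\equiv X_\tau. \tag{4.4}$$
Applying $r_v$ to $\sigma=\Phi_{v'}\sigma+\partial b_{v'}\sigma$, we obtain $r_v\equiv r_{v'}$.

Take a partition of unity $\chi_a$ on $\mathbb P$ of mesh $1/N$, and a generic $v_a$ in each support. Put $r=\sum\chi_ar_{v_a}$ on orbit representatives, and extend equivariantly. Locally $r\equiv r_v$, so $r\partial\equiv0$ and $\bar\partial r\equiv0$.

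Define $j$ in the same way, from a partition of unity of mesh $1/N$ on $\mathcal X/G$ and the Delaunay cells of generic sample points. Then (4.4) gives $rj\equiv1$.

Finally put $\tilde b=\sum\chi_ab_{v_a}$ and $\tilde\Phi=\sum\chi_a\Phi_{v_a}$. We define $\kappa$ on orbit representatives by induction on the codimension:
$$\kappa\sigma=\tilde bz,\qquad z=\sigma-jr\sigma-\kappa\partial\sigma .$$
Then $\partial\kappa\sigma=z-\tilde b\partial z-\tilde\Phi z$. The inductive hypothesis gives $\partial z\equiv jr\partial\sigma\equiv0$.

In positive codimension $\tilde\Phi z\equiv0$. In codimension zero we have $r_{v_a}z\equiv rz\equiv0$. Distinct Delaunay cells at $v_a$ give distinct surfaces, so again $\tilde\Phi z\equiv0$. Hence $\partial\kappa\sigma\equiv z$. □

### 4.3. The variation of the determinant

We use the following theorem of Demailly ([D1, Théorèmes 2.16 and 3.14]; see also [MM, §3.2]). Consider a smooth Hermitian holomorphic line bundle with curvature $\Theta$, near the closure of a coordinate ball. Let $\mathcal N(N,\lambda)$ count the Dirichlet eigenvalues at most $\lambda N$ of the $\bar\partial$-Laplacian on $(0,k)$-forms with values in its $N$-th power. Then
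$$\lim_{\lambda\to0}\ \limsup_{N\to\infty}N^{-n}\mathcal N(N,\lambda)\le C_n\int\mu(\Theta), \tag{4.5}$$
the integral being taken over the ball.

**Proposition 4.3.** *There is $t_0=t_0(\delta,\epsilon,L)>0$ such that, for $0\le s\le s+t\le L$ and $t\le t_0$,*
$$\limsup\big(\Lambda(f_{s+t})-\Lambda(f_s)\big)\le Ct\,\big(m(\delta)+C_\delta\epsilon\big),$$
*where $C$ depends only on $G$.*

**Proof.** *Passing to forms on $Y_0$.* The operator $T=1-D\kappa^*-\kappa^*D$ induces the identity on $\mathcal H$. By Proposition 4.2,
$$T\equiv r^*j^*\pm(\bar\partial\kappa)^* .$$
The second summand lowers the codimension, so it is nilpotent and it kills the image of the first. Hence $T^{2g}\equiv r^*J$, where $J$ is the transpose of a controlled map.

Represent $\mathcal H$ by a space of smooth cocycles $F$ with $\|F\|_{f_s}\le2\|[F]\|_{f_s}$. Put $\alpha=j^*T^{2g}F$, a $(0,k)$-form on $Y_0/G$. Since $rj\equiv1$, we have $T^{2g}F\equiv r^*\alpha$.

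The component of the cocycle $T^{2g}F$ on trivalent cells is $\bar\partial$-closed. Moreover
$$r\,\bar\partial j=\bar\partial(rj)-(\bar\partial r)j\equiv0 .$$
Therefore $\bar\partial\alpha=(\bar\partial j)^*T^{2g}F$ is obtained from $F$ by a negligible map. We also have $Dr^*\equiv r^*\bar\partial$. Choose $t_0$ so that (4.2) holds for the finitely many negligible maps just met.

Let $Y=\{p<L+1\}/G$. Let $\chi$ be a cutoff, compactly supported in $Y$, which equals $1$ where $p\le L$. For a smooth $(0,k-1)$-form $u$ on $Y$, the cocycle $T^{2g}F-Dr^*(\chi u)$ represents $[F]$. Since $f_{s+t}=f_s$ where $\chi\neq1$, the estimate (4.3) gives
$$\|[F]\|_{f_{s+t}}\lesssim\|F\|_{f_s}+\|\alpha-\bar\partial u\|_{f_{s+t}}+\|u\|_{f_s}. \tag{4.6}$$
Here and below, norms of forms are taken over $Y$.

*Smoothing.* By (2.1), for small $\theta$ the functions $\psi_s$ of Section 3 do not involve the diagonals of Delaunay polygons. They therefore define smooth metrics on the pullback of $\mathcal O(1)$ near $\overline Y$, and $|\psi_s-\log f_s|\le2\theta$. We have $-1\le\partial_s\psi_s\le0$, and this derivative is supported in the compact set $Y_1=\{p\le L+\frac12\}/G$.

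Write $|\cdot|_x$ for the $L^2$ norm with weight $e^{-N\psi_x}$. For $s\le x\le s+t$, define a Hermitian form on $\mathcal H$ by
$$Q_x(F)=\|F\|_{f_s}^2+\inf_u\big(|\alpha-\bar\partial u|_x^2+|u|_s^2\big).$$
Taking $u=0$ gives the first of the following inequalities, and (4.6) gives the second:
$$Q_s\lesssim e^{2\theta N}\|\cdot\|^2_{f_s},\qquad\|\cdot\|_{f_{s+t}}^2\lesssim e^{2\theta N}Q_{s+t}. \tag{4.7}$$

*Differentiating.* The infimum is attained in the completion for the graph norm, and the minimizer $u$ is linear in $F$. Put $\zeta=\alpha-\bar\partial u$. The Euler–Lagrange equation reads
$$\bar\partial^*\zeta=e^{N(\psi_x-\psi_s)}u,$$
so $|\bar\partial^*\zeta|_x\le|u|_s$. By (4.2), $|\bar\partial\zeta|_x=|\bar\partial\alpha|_x\le\|F\|_{f_s}$ for small $\theta$ and large $N$. Thus
$$|\zeta|_x^2+|\bar\partial\zeta|^2_x+|\bar\partial^*\zeta|_x^2\le Q_x(F). \tag{4.8}$$

Keeping $u$ fixed while $x$ increases, we find for almost every $x$
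$$\frac{d}{dx}\log\det Q_x\le N\sum_i\int_{Y_1}|\zeta_i|^2e^{-N\psi_x}, \tag{4.9}$$
where the $\zeta_i$ correspond to a $Q_x$-orthonormal basis.

Cover $Y_1$ by finitely many coordinate balls in $Y$, with multiplicity bounded in terms of $n$. Choose cutoffs $0\le\chi_a\le1$ in these balls with $\sum\chi_a^2\ge1$ on $Y_1$. On each ball the flat unitary bundle $W$ is trivial.

By (4.8), the map $F\mapsto\chi_a\zeta$ has norm at most $1$. It takes values in the Dirichlet form domain, with energy at most $C'Q_x(F)$. Splitting the spectrum at $\lambda N$ gives
$$\sum_i|\chi_a\zeta_i|_x^2\le\mathcal N_a(N,\lambda)\dim W+\frac{C'\dim\mathcal H}{\lambda N}.$$

Apply (4.5) and Proposition 3.1. The right side of (4.9), divided by $N^{n+1}\dim W$, has upper limit at most $C(m(\delta)+C_\delta\epsilon)$. It is also uniformly bounded, so we may integrate in $x$. We conclude by (4.7), letting $\theta\to0$. □

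Now divide $[0,L]$ into intervals of length at most $t_0$. Together with (4.1) and Lemma 4.1, the proposition gives
$$L\beta\le C_\delta+C\epsilon(L+2)+CL\big(m(\delta)+C_\delta\epsilon\big).$$
Let $\epsilon\to0$, then $L\to\infty$, then $\delta\to0$. We get $\beta=0$, which proves the first part of Theorem 1.2.

## 5. The generating function for bridgeless graphs

Let $\chi_g$ be the sum of $(-1)^{\#\text{edges}}/|\mathrm{Aut}|$ over the unmarked bridgeless graphs of genus $g$. The same sum over all connected graphs with valences at least $3$ equals $-B_g/g(g-1)$, where $B_g$ is the Bernoulli number [Ko], [Ge]. To compare the two sums we separate the trees from the parts which carry the genus. This is a usual device in computing Euler characteristics of moduli spaces; see [BGP].

**Proposition 5.1.** *We have $\chi_g=0$ for odd $g$, and $\chi_{2h}=(-1)^{h+1}a_h$.*

**Proof.** Give weight $t$ to a vertex and $-1/t$ to an edge. Cutting all bridges presents a graph as a tree of bridgeless pieces with legs. Mark legs by $x$. There are three kinds of pieces.

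- Single vertices contribute $t(e^x-1-x-x^2/2)$.
- Cycles contribute $\sum_{i\ge1}(1-e^x)^i/2i=-x/2$.
- Pieces of genus $g\ge2$ contribute $\chi_g(te^x)^{1-g}$. Indeed, legs multiply each vertex by $e^x$ and each edge by $\sum_{i\ge0}(1-e^x)^i=e^{-x}$.

The sum over trees is the critical value in $x$ of the sum of these series and $tx^2/2$. With $u=te^x$, this says
$$-\sum_{g\ge2}\frac{B_g\,t^{1-g}}{g(g-1)}=\operatorname{crit}_u\Big[u-t-\big(t+\tfrac12\big)\log\frac ut+\sum_{g\ge2}\chi_gu^{1-g}\Big].$$
Put $z=t+\frac12$. The equation of the critical point is
$$z=u+\sum_{g\ge2}(1-g)\chi_gu^{1-g}.$$
Differentiating the critical value with respect to $t$ gives
$$\log u=\log t+\frac1{2t}-\sum_{g\ge2}\frac{B_g}{g\,t^g}=\log z-\sum_{h\ge1}\frac{B_{2h}(1/2)}{2h\,z^{2h}} ,$$
both series being the asymptotic expansion of the digamma function at $t+1$.

So $u$ is an odd series in $z$, and $\chi_g=0$ for odd $g$. Computing the residue of $z^{2h}du/u$ in each of the two variables, we obtain
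$$[u^{-2h}]\,(z/u)^{2h}=B_{2h}(1/2).$$
After the substitution $u^{-2}=-y^2$, this is the recursion (1.1). □

Hence the sum of $(-1)^{\text{codimension}}/|\mathrm{Aut}|$ over bridgeless graphs of genus $2h$ is $(-1)^ha_h$.

The Euler characteristic with coefficients in $V_N\otimes W$ is a sum of traces of graph automorphisms. A nontrivial automorphism acts nontrivially on $U$. Unless it acts as $-1$, its trace on $V_N$ is $O(N^{g-2})$. If it acts as $-1$, its leading contributions for $N$ and $N+1$ cancel. This proves the second part of Theorem 1.2.

## 6. The $L^2$-Betti numbers

### 6.1. Graphs without bridges

The group $\mathrm{Out}(F_g)$ is residually finite. Let $Q_i$ be its quotients by a chain of finite index normal subgroups with trivial intersection. Let $M$ be a finite dimensional representation defined over $\mathbb Q$.

By Lück's theorem [Lü], the normalized Betti numbers with coefficients in $M\otimes\mathbb C[Q_i]$ converge to the $L^2$-Betti numbers twisted by $M$. For sofic groups, twisting by $M$ multiplies $L^2$-Betti numbers by $\dim M$ [BJ]. Thus
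$$\lim_i\frac{\dim H^k(M\otimes\mathbb C[Q_i])}{|Q_i|}=b_k^{(2)}\dim M. \tag{6.1}$$

Take $M=V_N$. Theorem 1.2 is uniform in $W=\mathbb C[Q_i]$, so $b_k^{(2)}=0$ for $k\neq g/2$. Proposition 5.1 gives the remaining number. This proves Theorem 1.1.

### 6.2. Graphs with bridges

We prove Corollary 1.3. The *cores* of a graph are the components of the union of its non-separating edges. Order graphs first by increasing number of cores, and then by decreasing number of ends of bridges lying on cores.

Contracting a bridge which touches a core lowers this order, and all other contractions preserve it. The associated graded complex is therefore a sum of complexes induced from stabilizers of free splittings. Up to finite index, each summand is a tensor product of factors of the following three kinds, and codimensions add.

- *A complex of trees with labelled legs.* Its homology lies in codimension zero [RW].
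- *A circle with $s\ge1$ labelled points, which may coincide.* For $s=1$ there is one cell, of codimension zero. For $s\ge2$ the points move in a torus, and the $L^2$-homology vanishes.
- *A bridgeless graph of genus $g'\ge2$ with $s$ labelled points, which may coincide.* Its group $\Gamma$ is an extension of $\mathrm{Out}(F_{g'})$ by $F_{g'}^s$.

In the last case, take a residual chain $\Gamma_i$ in $\Gamma$. Forgetting the points gives a spectral sequence, whose terms are the groups $H^a$ of genus $g'$ with coefficients
$$M_{i,b}=H_b\big(F_{g'}^s,\mathbb C[\Gamma/\Gamma_i]\big),$$
placed in codimension $a+s-b$. For $b<s$, Lück's theorem gives $\dim M_{i,b}=o([\Gamma:\Gamma_i])$.

Now tensor with the regular representation of a finite quotient of $\mathrm{Out}(F_{g'})$, chosen large enough in terms of $i$, and apply (6.1). By Theorem 1.1 and Lück's theorem for $\Gamma$, the $L^2$-homology of this factor lies in codimension $g'/2$.

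The genera of the cores add up to $g$. By the Künneth formula, the graded complex has no $L^2$-homology in codimension greater than $g/2$. The same then holds for the full complex, which proves Corollary 1.3.

The table lists the first nonzero values given by Theorem 1.1.

| $g$ | $2$ | $4$ | $6$ | $8$ |
|---|---|---|---|---|
| number of edges | $2$ | $7$ | $12$ | $17$ |
| $b^{(2)}_{g/2}$ | $\frac1{24}$ | $\frac1{640}$ | $\frac{305}{580608}$ | $\frac{87983}{199065600}$ |
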